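\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\piorb}{\pi_1^{\mathrm{orb}}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[4-manifolds with large finite symmetry]{Smooth classification of nonnegatively curved 4-manifolds with large finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
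\maketitle

Five closed simply connected 4-manifolds are known to carry a metric of nonnegative sectional curvature: $\Sph^4$, $\CP^2$, $\Sph^2\times\Sph^2$ and $\CP^2\#\pm\CP^2$. In the presence of an isometric circle action this list is complete. Up to homeomorphism that goes back to Hsiang and Kleiner \cite{HK}, Kleiner \cite{Kl}, and Searle and Yang \cite{SY}. The diffeomorphism type then follows from \cite{Fi1,Fi2,Pa} and the Poincar\'e conjecture. Grove and Wilking \cite{GW} determined the action as well, by showing that it extends to a smooth $\T^2$ action. Harvey and Searle \cite{HS2} carried their theorem over to almost nonnegative curvature.

We show that neither conclusion requires a continuous symmetry. For instance, we obtain

\begin{main}\label{prime}
There is a universal constant $N$ such that a closed simply connected nonnegatively curved $4$-manifold with an effective isometric $\Z_p$ action, $p\ge N$ a prime, is diffeomorphic to $\Sph^4$, $\CP^2$, $\Sph^2\times\Sph^2$ or $\CP^2\#\pm\CP^2$. Moreover, $\Z_p$ acts as a subgroup of a smooth $\T^2$ action.
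\end{main}

This is a special case of a result about arbitrary finite groups.

\begin{main}\label{general}
There is a universal constant $N$ with the following property. Let $M$ be a closed simply connected Riemannian $4$-manifold with $\sec\cdot\diam^2\ge-1/N$, and let $G$ be a finite group of isometries of order at least $N$. Then $M$ is diffeomorphic to $\Sph^4$, $\CP^2$, $\Sph^2\times\Sph^2$ or $\CP^2\#\pm\CP^2$, and $G$ has a subgroup of index less than $N$ whose action extends to an effective smooth $\T^2$ action.
\end{main}

By \cite{OR,GK} these torus actions are linear on $\Sph^4$ and $\CP^2$, and on the other three manifolds they are induced by the linear $\T^4$ action on $\Sph^3\times\Sph^3$. One has to allow a subgroup, since $G$ need not be abelian. No lower volume bound and no upper curvature bound is assumed. In particular, a nonnegatively curved metric on any further closed simply connected 4-manifold, such as an exotic sphere, has fewer than $N$ isometries.

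Earlier work on finite symmetry, beginning with Yang \cite{Yg}, concerns the Euler characteristic, the homeomorphism type and the abstract group. Hicks \cite{Hi} proved $\chi(M)\le5$ for $\Z_p\times\Z_p$ with $p$ large. In positive curvature Fang \cite{Fa} proved $\chi(M)\le7$ for all large groups, and found the homeomorphism type for large noncyclic groups of odd order. For circle actions the smooth structure is read off from a 3-dimensional orbit space. For a finite group $M/G$ is again 4-dimensional, and this is the difficulty we have to overcome.

\medskip
The proof is by contradiction. As $|G|\to\infty$ the orbifolds $M/G$ collapse to an Alexandrov space of dimension at most three, while $M$ itself may or may not collapse. We cut $M$ into invariant pieces which are mostly linear balls and $\Disc^3$ bundles over the circle. These meet in solid tori and lens spaces, where torus actions are unique up to isotopy and can therefore be matched. The bundles come from a fibration lemma which needs no regularity of the limit (section 3). When the limit is 3-dimensional, a knot has to be excluded. We do this with the branched cover argument of \cite{GW}, although the knot now need not consist of singular orbits (sections 4 and 5).

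The approach owes much to the study of collapsed manifolds by Shioya and Yamaguchi \cite{ShY,Y2}, but we do not use their structure theorems. Our fibration lemma is a relative of Yamaguchi's fibration over the Albanese torus \cite{Y1}. The treatment of fixed spheres in section 7 starts from an asymptotic form of the concavity used by Grove and Searle \cite{GS}.

\section{Toric pieces}

In this section $G$ is a finite abelian group of order greater than $8$, acting smoothly, effectively and preserving orientations. A \emph{torus action} is an effective smooth $\T^2$ action extending that of $G$, and a $G$-manifold is \emph{toric} if it has one. Two torus actions are \emph{isotopic} if, up to an automorphism of $\T^2$, they are conjugate by a diffeomorphism which is $G$-equivariantly isotopic to the identity. A \emph{ball bundle} is an equivariant $\Disc^3$ bundle over a circle on which $G$ acts by rotations. We count $\Sph^3$ and $\Sph^1\times\Sph^2$ as lens spaces, round corners when convenient, and write $K$ for the orientable interval bundle over the Klein bottle.

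We use geometrization freely, also in its equivariant form \cite{DL,MS}: a finite group acting on a closed geometric 3-manifold preserves a geometric structure, and finite group actions on $\Disc^3$, $\Sph^1\times\Disc^2$, $T^2\times I$ and $K$ are standard. We also recall that a compact connected orientable 3-manifold with nonempty toral boundary and virtually solvable fundamental group is one of
\begin{equation}\label{three}
\Sph^1\times\Disc^2,\qquad T^2\times I,\qquad K.
\end{equation}

\begin{lem}[Gluing]\label{glue}
\begin{enumerate}
\item[a)] Let a solid torus or lens space be cut into invariant solid tori and copies of $T^2\times I$ with invariant boundary tori. Each of these tori is toric, and a torus action on one of them extends over all the pieces.
\item[b)] Any two torus actions on a solid torus or on a lens space are isotopic. Hence the union of two toric $4$-manifolds along a lens space, or along a solid torus preserved by both torus actions, is toric.
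\item[c)] If $U$ is a linear $4$-ball or a ball bundle, every torus action on $\partial U$ extends to $U$.
\end{enumerate}
\end{lem}

\begin{proof}
a) Being abelian of order greater than $8$, the group acts on each torus by translations. So the standard actions on the pieces are toric. Two torus actions on $T^2$ descend to free transitive actions on $T^2/G$. They are therefore isotopic, and the claim follows.

b) Let $V$ be a solid torus. By a) we may assume that the actions agree on $\partial V$. Then they have the same singular isotropy group, and are conjugate by a diffeomorphism which is the identity on $\partial V$. It descends to the solid torus $V/G$, whose singular set is empty or the core. In the first case it is isotopic to the identity relative to the boundary. In the second case we straighten it near the core. What remains is a diffeomorphism of $T^2\times I$. Relative to the boundary it is isotopic to a twist, which commutes with the action. All these isotopies lift to $V$.

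For a lens space $Y$, a principal orbit in $Y/G$ bounds a tubular neighborhood of a singular circle, or else $Y/G$ is a manifold and the orbit is a Heegaard torus. In both cases it is unique up to isotopy, in the latter by \cite{Wa,Bo} and, for $\Sph^1\times\Sph^2$, the light bulb trick. This reduces the claim to solid tori.

c) By b) it suffices to see that $U$ is toric if $\partial U$ is. For a ball, $G$ lies in a maximal torus of $\SO(4)$. For a ball bundle, the singular set of $\partial U/G$ is empty or consists of two circles, each of degree one over the base. So the fiber of $U/G$ is the quotient of $\Disc^3$ by a cyclic rotation group, and the monodromy preserves the ends of the axis. It is isotopic to the identity: by Cerf's theorem if the group is trivial, and otherwise by straightening near the axis and the boundary, which leaves a solid torus. Thus $U/G$ is a product, and its obvious $\T^2$ action lifts to a torus action on $U$.
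\end{proof}

\section{Limits of orbit spaces}

The rest of the paper is devoted to the following

\begin{thm}\label{seq}
Let $M_i$ be closed simply connected $4$-manifolds of diameter one with $\sec\ge-1/i$. Let $G_i$ be finite abelian groups of isometries, trivial on homology, with $\chi(M_i^{G_i})=\chi(M_i)$ and $|G_i|\to\infty$. Then, along a subsequence, $\chi(M_i)\le4$ and $M_i$ is toric for a subgroup of $G_i$ of bounded index.
\end{thm}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $(M_i,G_i)$ is a counterexample for $N=i$. The Betti numbers of $M_i$ are bounded \cite{Gr}, so by Minkowski's lemma we may assume that $G_i$ is trivial on homology. A Sylow subgroup has an orbit whose length divides $\chi(M_i)>0$, and hence has a subgroup of bounded index which embeds in $\SO(4)$. By Jordan's theorem the $G_i$ therefore contain cyclic subgroups of unbounded order. Theorem \ref{seq} applies to them by the Lefschetz formula. By \cite{OR} we may thus assume that $M_i$ is a fixed manifold $M$ from our list.

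By \cite[Theorem 1.1]{Mu}, every finite group acting effectively on $M$ has an abelian subgroup $A$ with $\chi(M^A)=\chi(M)$ whose index is bounded in terms of $M$. A second application of Theorem \ref{seq} gives a contradiction.
\end{proof}

From now on limits are taken along a fixed nonprincipal ultrafilter, and assertions are meant for almost all $i$. We usually drop the index. \emph{Bounded} means bounded independently of $i$. For Alexandrov geometry we refer to \cite{BGP,Pe2,Ka}.

If $g\in G$ has prime order, then $\chi(M^g)=\chi(M)$ is the total Betti number of $M$. By the Smith inequality $M^g$ consists of points and 2-spheres. Since $\chi(M^G)=\chi(M)$, the group $G$ fixes each of these points, and either two points or all of each sphere. At a fixed point $p$ we have $G\subset\T^2\subset\SO(4)$. So the singular set consists of $F:=M^G$ and boundedly many spheres which $G$ rotates.

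Let $H_p\subset\T^2$ be the Hausdorff limit of $G$. It is $\T^2$ or the kernel of a character, and it contains $G$ because a circle has no small subgroups. Passing to a subgroup of bounded index, which preserves the hypotheses, we assume that
\begin{center}
\emph{$H_p$ is connected for all $p\in F$.}
\end{center}
Then the pointwise stabilizer of a rotated sphere has unbounded index, and $G$ is generated by elements which tend to the identity of $\T^2$.

A \emph{limit} is a pointed limit $X$ of $\lambda_iM/G$, with $\lambda_i\ge1$ and base points at bounded distance from $F$. It is a nonnegatively curved Alexandrov space of dimension $1$, $2$ or $3$. We write $P\subset X$ for the limit of $F$. The limit with $\lambda_i=1$ is denoted by $X_0$. It is compact and, like $M/G$, simply connected. A point of $X$ is \emph{regular} if its tangent cone is Euclidean, and \emph{strained} if it has a $(\dim X,\delta)$-strainer for a small fixed $\delta$.

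A \emph{domain} is a compact connected set $D\subset X$ bounded by finitely many faces, each in a noncritical level of a distance function. At most two faces may meet. Where they do, one function must belong to a $\delta$-strainer, and the other must have gradient at least $c\gg\delta$ and all its shortest paths $\delta$-orthogonal to that strainer.

These conditions lift to $M$. Invariant Greene--Wu smoothings of the lifted functions, which have almost the same Lipschitz and semiconcavity constants, cut out an invariant manifold with corners $W(D)\subset M$. By the isotopy lemma it is unchanged, as a $G$-manifold, when the faces move through such positions. In particular $D$ can be enlarged slightly without changing $W(D)$ or the homotopy type of $D$. Faces and corners are treated as domains by means of collars. We put
\[
\Gamma(D)=\piorb(W(D)/G),
\]
and write $W_x$ and $\Gamma_x$ when $D$ is a small ball about $x$.

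By Toponogov's theorem at a fixed point, the small generators of $G$ have displacement $o(1)$ on $W=W(D)$. Hence $W$ is connected and $\pi_1(W)$ maps onto $\pi_1(D)$. Moreover,
\begin{equation}\label{euler}
\chi(W)=\chi(W/G)=\chi(F\cap W).
\end{equation}
Indeed, Gromov's estimate \cite{Gr} bounds the rank of the map from the homology of $W$ to that of its enlargement. So $W$ has bounded Betti numbers, and a subgroup of bounded index acts trivially on $H_*(W;\Q)$. Each of its cosets contains an element whose fixed point set is exactly $F$. Thus all Lefschetz numbers equal $\chi(F\cap W)$, and so does their mean $\chi(W/G)$.

Near a strained point $y$ the lifted strainer map is a trivial bundle. So $W_y$ is homotopy equivalent to a closed connected orientable manifold $L$ of dimension $4-\dim X$, the \emph{fiber}. The strained points in the interior of $D$ form a connected set. Hence the image $\Lambda$ of $\Gamma_y$ in $\Gamma(D)$ is well defined up to conjugacy. It maps onto $G$. The next lemma follows ideas of Fukaya and Yamaguchi \cite{FY1}.

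\begin{lem}[Local Groups]\label{local}
The subgroup $\Lambda$ is normal in $\Gamma(D)$. For each $x\in X$ the group $\Pi_x=\Gamma_x/\Lambda$ has bounded order.
\end{lem}

\begin{proof}
It suffices to treat $\Gamma_x$, since $\Lambda$ can then be transported along any loop through a chain of small balls. Rescale so slowly that $W_x/G$ converges to $T_xX$ and that $\Gamma_x$ is still generated by loops of length $o(1)$ at the center. The universal covers converge to an Alexandrov space $(Y,o)$ with a closed group $J$ of isometries and $Y/J=T_xX$. By \cite{FY2}, $J$ is a Lie group.

Let $\tilde y\in Y$ lie over a regular point. Its isotropy group acts trivially on the corresponding tangent cone of $Y/J^0$, because the quotient of that cone is Euclidean of the same dimension. So it acts trivially on $Y/J^0$. Thus $J^1=J^0J_{\tilde y}$ is the kernel of the action on $Y/J^0$, an open normal subgroup.

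The group $\Lambda$ is generated by elements of displacement $o(1)$ at $\tilde y$, and it contains all elements whose displacement there is below some fixed positive number. It therefore contains every sequence converging to an element of $J^1$. This applies to conjugates of its generators by those of $\Gamma_x$, so $\Lambda$ is normal. The compact group $J_o$ meets finitely many cosets of $J^1$. The corresponding cosets of $\Lambda$ are closed under multiplication and contain the generators of $\Gamma_x$. This bounds the index.
\end{proof}

The $\Pi_x$-covers of $W_x/G$ converge to a locally Alexandrov space $\hat B$, the \emph{chart} at $x$. The group $\Pi_x$ acts effectively on $\hat B$ with quotient $B(x,r)$, and fixes the single point over $x$. We denote the space of directions at that point by $\hat\Sigma_x$. For a domain $D\subset B(x,r)$, the index of the image of $\Gamma(D)$ in $\Gamma_x$ is the number of components of the preimage of $D$ in $\hat B$. In particular $\pi_1(\partial W_x)\to\pi_1(W_x)$ is onto if $\dim X\ge2$. Put
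\[
E=\{x\in X-P:\Pi_x\neq1\}.
\]
The isotropy group in $\hat B$ over a point $y$ is the image of $\Pi_y$. If all the maps $\Pi_y\to\Pi_x$ are injective on a domain $D$, for example if $D$ misses $E\cup P$, then the charts form an orbifold atlas and
\begin{equation}\label{orb}
\Gamma(D)/\Lambda\cong\piorb(D).
\end{equation}
To see this, fix a fine finite cover of $D$ by balls. Over each ball, orbifold coverings of $D$ and coverings of $W(D)/G$ on which $\Lambda$ acts trivially are both given by $\Pi_x$-sets. This identification is compatible with passing to smaller balls, so the two kinds of coverings are glued from the same data.

Suppose that $\dim X=2$. Interior points of $E$ have cone angle at most $\pi$, so only finitely many lie in a compact set. At a boundary point $y$ with angle close to $\pi$ we have $|\Pi_y|\le2$, since $\hat\Sigma_y$ has length at most $2\pi$. Over a box around $y$ lies a product $V\times I$, where $V\simeq W_y$ is a 3-manifold with boundary $L$. We call $V$ a \emph{cap}. For any $x\in\partial X$, the manifold $\partial W_x$ consists of two caps joined by $L\times I$.

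\section{Fibrations over the circle}

The following lemma replaces an analysis of the singular strata of $X$.

\begin{lem}[Fibration]\label{fib}
Let $D$ be a domain with $H_1(D;\Q)=0$. Suppose that $W=W(D)$ has connected nonempty boundary and $\chi(F\cap W)=0$. Then $W$ fibers equivariantly over a circle on which $G$ acts by rotations.
\end{lem}

\begin{proof}
Since $b_1(M/G)=0$ and $\partial W$ is connected, duality gives $b_3(W/G)=0$. By \eqref{euler} we get $b_1(W/G)>0$, so $\Gamma(D)$ maps onto $\Z$. Enlarge $D$ twice, $D\subset D'\subset D''$, and work in the universal cover of $W(D'')$. Fix a base point $o$ and a constant $R$ exceeding three times the intrinsic diameter of $W(D')/G$. Let $\xi\colon\Gamma(D)\to\R$ be the multiple of our epimorphism whose maximum is $1$ on loops at $o$ in $W(D')/G$ of length at most $R$.

Cutting a high power of a loop in $W(D')/G$ into pieces shows that $|\xi|$ is at most a constant $C$ times the length. So, with the intrinsic distance over $D'$, the function $u_0(z)=\inf_\gamma\{\xi(\gamma)+C\,d(z,\gamma o)\}$ is $C$-Lipschitz. Replace it by $\inf_w\{u_0(w)+C'd(z,w)^2\}$ for a large constant $C'$, and smooth equivariantly. After increasing $C$ we have, over a neighborhood of $D$, a smooth function $u$ with
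\[
u(\gamma z)=u(z)+\xi(\gamma),\qquad|\nabla u|\le C,\qquad\operatorname{Hess}u\le C.
\]
We show that neither $u$ nor its restriction to the boundary has a critical point. For $x\in D'$ choose points $z$ over a sequence converging to $x$, and put
\[
a(x,s)=\lim\,\max\{\xi(\gamma):d(z,\gamma z)\le s\}.
\]

\smallskip\noindent
{\bf Step 1.} We have $a(x,s)>0$ for all $x$ and all $s>0$.

\smallskip
The set of points $x$ for which this holds is clearly closed. It is also open. For let $d(z,z')<\rho$ with $\rho$ small, and let $n$ bound the number of $s$-separated points in $B(z,3\rho)$. Choose $\gamma$ with $d(z,\gamma z)\le\rho/n$ and $\lim\xi(\gamma)>0$. Two of the points $\gamma^jz'$, $0\le j\le n$, are $s$-close. So a positive power of $\gamma$ moves $z'$ by at most $s$.

If the set were empty, then by compactness $\xi$ would tend to zero on all loops shorter than some fixed $s$. Loops of length at most $R$ converge to a loop in $D'$, a multiple of which bounds. Subdividing the bounding chain, we find that this multiple of our loops is homologous to a sum of boundedly many short loops. This contradicts the normalization of $\xi$.

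\smallskip\noindent
{\bf Step 2.} For $x\in D$ the number $\mu=\limsup_{s\to0}a(x,s)/s\le C$ is positive.

\smallskip
Choose finitely many points $w_j\in X$ whose directions are $\pi/4$-dense in $\Sigma_x$. Each $x'$ near $x$ satisfies $d(w_j,x')\le d(w_j,x)-\frac12d(x,x')$ for some $j$. The lifts of the functions $d(w_j,\cdot)$ are invariant and uniformly semiconcave. So if $d(z,\gamma z)\le s$, the midpoint of $z$ and $\gamma z$ lies within $C_xs^2$ of some $\gamma'z$. One of $\gamma'$ and $\gamma'^{-1}\gamma$ carries half of $\xi(\gamma)$, whence
\[
a(x,s/2+C_xs^2)\ge a(x,s)/2.
\]
Iterating this from a small $s$ and using Step 1, we obtain $\mu>0$.

\smallskip\noindent
{\bf Step 3.} There are no critical points near $x$.

\smallskip
Given $\eps>0$, choose $s$ small with $a(x,s)\ge(1-\eps)\mu s$ and $a(x,t)\le(1+\eps)\mu t$ for $t\le3s$. If $\gamma$ realizes $a(x,s)$, then $d(z,\gamma^2z)\ge2(1-3\eps)s$. So at every $z'\in B(z,\eps s)$ the directions $v^\pm$ to $\gamma^{\pm1}z'$ are almost opposite. The Hessian bound gives $\langle\nabla u,v^+\rangle\ge\mu/2$. For a function $\varphi$ defining a face, invariance and semiconcavity give $\langle\nabla\varphi,v^\pm\rangle\ge-\mathrm{const}\cdot s$. Hence $|\langle\nabla\varphi,v^+\rangle|$ is as small as we please. It follows that $\nabla u$ is neither zero nor normal to the rounded boundary.

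Finitely many such neighborhoods cover $D$. Thus $u$ induces the required fibration $W\to\R/\xi(\pi_1(W))$.
\end{proof}

\begin{cor}[Filling]\label{fill}
Assume in addition that the image of $\pi_1(\partial W)$ in $\pi_1(W)$ is normal, and that $\partial W$ is a lens space or $\pi_1(W)$ is virtually cyclic. Then $W$ is a ball bundle.
\end{cor}

\begin{proof}
The quotient by that image is a quotient of $\pi_1(M)$, so $\pi_1(\partial W)\to\pi_1(W)$ is onto. In both cases, then, the fiber of the fibration has finite fundamental group, and its boundary consists of spheres. Hence $\pi_1(\partial W)=\pi_1(W)=\Z$. So the fiber is simply connected with connected boundary, and is a ball by the Poincar\'e conjecture.
\end{proof}

\begin{lem}\label{dim3}
If $\dim X=3$, then $X-P$ is a topological manifold without boundary on which \eqref{orb} holds. The groups $\Pi_x$, $x\notin P$, are cyclic. The set $E$ is a locally flat, locally extremal curve along which $|\Pi_x|$ is locally constant.
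\end{lem}

\begin{proof}
The fiber is a circle, so $\Lambda$ is generated by the class $f$ of $L/G$. For $x\notin P$ the group $\Gamma_x$ is virtually cyclic, and $W_x$ is a ball bundle by Corollary \ref{fill}. Thus $\Gamma_x$ embeds in $\R\times G$. It is abelian, and $f$ has infinite order in it. Since $\Lambda$ maps onto $G$, the group $\Pi_x$ is a quotient of $\pi_1(W_x)=\Z$. For $y$ near $x$ the group $\pi_1(W_y)=\Z$ contains a nontrivial power of $f$. So it injects into $\Gamma_x$, and $\Pi_y$ injects into $\Pi_x$.

If $X-P$ had boundary, then at a generic boundary point $W_x$ would be homotopy equivalent to an orientable surface bounded by the circle $L$. Its Euler characteristic would be odd, contrary to \eqref{euler}. Since $\Gamma_x$ is abelian, the fibers near $x$ can be oriented coherently, so the strained part of $B(x,r)$ is orientable. Therefore $\Sigma_x$ and its branched cover $\hat\Sigma_x$ are 2-spheres, and $\Pi_x$ acts as a rotation group. The description of $E$ follows from the slice theorem \cite{HS1} in $\hat B$. Its extremality follows from that of orbit type strata \cite{PP}.
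\end{proof}

\section{Isolated fixed points}

We need a version of the gradient exponential map of Perelman and Petrunin \cite{Pe2} which is injective. Let $p\in F$. Smooth $\frac12d_p^2$ equivariantly, leaving it unchanged near $p$, and let $\psi_t$ be the gradient flow. Then
\[
\Phi_i(v)=\psi_t(\exp_p(e^{-t}v)),\qquad t\gg0,
\]
is an equivariant open embedding of $T_pM=\C^2$ into $M$. We choose the errors of the smoothing, in the $C^0$ norm and in the upper Hessian bound, small in terms of the individual manifold. Then $\Phi_i$ is $(1+o(1))$-Lipschitz on bounded sets, and $o(1)$-close to $\exp_p$ along shortest paths.

In a limit $X$ containing $p$ we get a 1-Lipschitz map $\Phi\colon\C^2/H_p\to X$ which carries dilations to the gradient flow of $\frac12d_p^2$. Every $x\in X$ is reached by a shortest path $t\mapsto\Phi(tv)$ with $v\in\Sigma^*:=\Sph^3/H_p$. We call $v$ an \emph{initial vector} of $x$. The angle at $p$ between two such paths is at most the distance between their initial vectors.

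Now let $p$ be isolated in $F$. If $H_p=\T^2$, then $\Sigma^*=[0,\pi/2]$. Otherwise $H_p$ is a circle with coprime weights $k,\ell\ge1$, and $\Sigma^*$ is a 2-sphere with metric
\[
dt^2+\frac{\sin^2t\,\cos^2t}{k^2\cos^2t+\ell^2\sin^2t}\,d\theta^2,\qquad0\le t\le\pi/2.
\]
Call a space \emph{small} if it has a noncontracting map to $\Sph^2(1/2)$. The formula shows that $\Sigma^*$, and hence $\Sigma_p$, is small. If $k,\ell\ge2$, so is the double cover of $\Sigma^*$ branched at the poles. Moreover $\diam\Sigma^*=\pi/2$, and unless $k=\ell=1$ only the two poles realize the diameter. So each $\eta\in\Sigma^*$ has at most one point $\zeta$ at distance $\pi/2$, and then
\begin{equation}\label{excess}
d(\zeta,v)+d(v,\eta)=\pi/2\qquad\text{for all }v\in\Sigma^*.
\end{equation}

\begin{lem}[Ball]\label{ball}
If $\dim X\ge2$, then $W_p$ is a linear ball centered at $p$.
\end{lem}

\begin{proof}
Otherwise $d_p$ has critical points $x\in M$ with $d(p,x)\to0$. For any $y\neq p$ in $X$ the comparison angle at $p$ between $x$ and $y$ is at least $\pi/2-o(1)$. So all initial vectors are at distance $\pi/2$ from one point of $\Sigma^*$. They coincide, and $\dim X=1$.
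\end{proof}

In particular no other fixed point converges to $p$. Since $\partial W_p=\Sph^3$, the space $\Sigma_p$ is simply connected. It is an interval if $\dim X=2$. If $\dim X=3$ it is a 2-sphere by Lemma \ref{dim3}, and $H_p$ is a circle, so that $G=\Z_m$. In that case the weights are visible in $X$, even if $G$ acts freely on $W_p-p$.

\begin{lem}[Weights]\label{weights}
Let $\dim X=3$.
\begin{enumerate}
\item[a)] Near $p$, the set $E$ consists of one arc for each weight greater than one. It is the image under $\Phi$ of the corresponding axis, and $|\Pi_x|$ equals that weight on it.
\item[b)] The image of $f$ in $G\subset H_p$ is $e^{\pm2\pi i/m}$.
\item[c)] If $k,\ell\ge2$, the double cover of $\Sigma_p$ branched at the two directions of $E$ is small.
\end{enumerate}
\end{lem}

\begin{proof}
Choose two points with distinct initial vectors. There is $c>0$ such that any $v$ makes an angle at most $\pi/2-c$ with one of these vectors. As $\Phi$ is 1-Lipschitz, comparing distances to that point gives $d(p,\Phi(v))\ge c'|v|$ for small $v$. Hence $\Phi_i$ maps a fixed ball onto a set containing a fixed ball about $p$. For $x$ near $p$, the preimages in $\C^2/G$ of small balls around $x$ in $M/G$ are then connected. So $\Phi^{-1}(x)$, a nested intersection of their limits, is connected. Thus $\Phi$ is proper and monotone near $p$, and preimages of connected sets are connected.

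The preimage of a small sphere $\partial B(p,s)\cong\Sph^2$ meets each ray once, and we identify it with $\Sigma^*$. For $x\in\partial B(p,s)$ the set $\Phi^{-1}(x)$ is a continuum with connected complement in $\Sigma^*$. It therefore has a basis of disc neighborhoods $\Delta$. Thicken these radially and take their preimages in $\C^2$. The images of these sets under $\Phi_i$ are mutually nested with the pieces $W_x$ of decreasing radii. Within each of the two families the fundamental groups are stable. Hence
\[
\Gamma_x/\langle f^*\rangle\cong\piorb(\Delta),
\]
where $f^*$ is the image of a principal orbit of $H_p/G$ and the poles have orders $k$ and $\ell$.

At a regular $x$ whose preimage contains no pole this gives $f^*=f^{\pm1}$. Since $f^*$ is represented by a continuous family of loops of length $o(1)$, the same holds at every $x$. This proves b), and shows that $\Pi_x\cong\piorb(\Delta)$. This group is finite, so $\Delta$ contains at most one singular pole, and a) follows.

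For c), note that $p$ is an extremal point. So $E\cup\{p\}$ is extremal near $p$, and its two branches have distinct directions $u_1,u_2$ by relative stability \cite{Ka}. Blow up $\Phi$ at the origin. The resulting map $\Phi_0\colon\C^2/H_p\to T_pX$ is a limit of rescalings of the $\Phi_i$, so it has all the properties above. In particular it is homogeneous. It induces a monotone map $\phi\colon\Sigma^*\to\Sigma_p$ taking the poles to $u_1,u_2$.

The open set $O=\Sigma^*-\phi^{-1}\{u_1,u_2\}$ is connected, and $H^1(O;\Z_2)=\Z_2$ by Alexander duality. So it has only one connected double cover. The pull back of the branched cover of $\Sigma_p$ is connected by monotonicity. The restriction of the branched cover of $\Sigma^*$ is connected because $O$ contains a curve separating the poles. Therefore $\Phi_0$ lifts to a continuous map between the cones over the two branched covers, commuting with the involutions. The lift does not increase the lengths of curves, and every point has a preimage of the same norm. Choosing such preimages gives a noncontracting map into a small space.
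\end{proof}

\section{Unknotting and chains of balls}

In this section we prove Theorem \ref{seq} when $F$ is finite and $\dim X_0\ge2$. We use three results of Grove and Wilking \cite[Lemmas 2.6, 5.1, 5.2 and Theorem C]{GW} on a nonnegatively curved 3-dimensional Alexandrov space $X$.
\begin{enumerate}
\item[(i)] At most four points of $X$ have a small space of directions.
\item[(ii)] If $X$ is a 3-sphere and $c\subset X$ is an extremal circle, then $c$ is locally flat. The double branched cover $X_2(c)$ is nonnegatively curved, and its spaces of directions along $c$ are the double branched covers of those of $X$.
\item[(iii)] If moreover $|\pi_1(X_2(c))|\le2$, then $c$ is unknotted.
\end{enumerate}

\begin{thm}[Unknot]\label{unknot}
If $F$ is finite and $\dim X_0=3$, then $X_0$ is a $3$-sphere and $|F|\le4$. The set $E\cup P$ is either a disjoint union of arcs and points, or an unknotted circle.
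\end{thm}

\begin{proof}
We have seen that $X=X_0$ is a closed simply connected manifold and that the components of $E\cup P$ are points, arcs and circles. By (i) and Lemma \ref{ball} we have $2\le|F|=|P|\le4$.

Let $c$ be a circle component containing $n$ points of $P$ and missing $n'$. By Lemma \ref{weights}, $X_2(c)$ has $n+2n'$ points with small spaces of directions. Applying (i) to its universal cover gives
\[
|\pi_1(X_2(c))|\,(n+2n')\le4.
\]
So $c$ is unknotted.

Since $M-F$ is simply connected, \eqref{orb} shows that $\piorb(X-P)=1$. If $n=0$, the linking number with $c$ modulo $|\Pi_x|$, $x\in c$, would contradict this. Also $n\ne1$, because the two weights at a fixed point are coprime.

It remains to exclude $(n,n')=(2,1)$. Here the point off $c$ has weights $(1,1)$, since an arc of $E$ leaving it would have to return to it. Apply the $G$-signature theorem to the image of $f$ in $G$. By Lemma \ref{weights} b), the sum $\sum_p\pm\cot(\pi k_p/m)\cot(\pi\ell_p/m)$ is the signature of $M$. Letting $m\to\infty$ we get
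\begin{equation}\label{sum}
\sum_p\pm\frac1{k_p\ell_p}=0.
\end{equation}
This is impossible, as one term is $\pm1$ and the other two are at most $1/6$ in absolute value.
\end{proof}

The \emph{tube} of an arc $e$ in a limit $X$ is the set $\{d_e\le\eps\}$ minus the open $r$-balls about the ends of $e$, where $\eps\ll r$ are small. It is a domain if $e$ lies in an extremal curve. Indeed, $|\nabla d_e|$ is then bounded below near the curve \cite{PP}. On the $r$-spheres $e$ has two almost radial directions, since gradient flows preserve it, and shortest paths to $e$ make angles at least $\pi/2$ with both. The tube is also a domain if $e$ is a broken shortest path whose interior points are regular, since all blow-ups at such points are Euclidean.

\begin{lem}\label{vertex}
Let one or two arcs whose tubes are domains end at an isolated fixed point $p$. If $\dim X=2$, assume that they lie in $\partial X$. If $\dim X=3$, assume that together with $E$ they form at most two branches at $p$. Then the ends of the tubes in $\partial W_p$ are solid tori with complement a solid torus or $T^2\times I$, and $W_p$ has a torus action preserving them.
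\end{lem}

\begin{proof}
The ends are bounded by tori, by \eqref{euler}. All pieces of $\partial W_p$ have virtually solvable fundamental group. In dimension two they are caps or $L\times I$, and $L$ is a torus. In dimension three we use \eqref{orb}, since each piece lies over a disc with at most one cone point or over an annulus with none. As $K$ does not embed in $\Sph^3$, the claim follows from \eqref{three} and Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seq} for $F$ finite and $\dim X_0\ge2$]
We choose an arc $\tau\supset P$ with ends in $P$. If $\dim X_0=2$, the points of $P$ are boundary points of angle at most $\pi/2$. So $X_0$ is a disc, $|F|\le4$ by Gauss--Bonnet, and we take $\tau\subset\partial X_0$. If $\dim X_0=3$ and $E\cup P$ is a circle, we delete one component of $E$ from it. Otherwise we join the components of $E\cup P$ end to end by broken shortest paths in general position with regular break points. Their interiors are regular by \cite{Pe1}.

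Cut $X_0$ into small balls about the points of $P$, the tubes of the edges of $\tau$, and the remaining domain $D$. By Perelman's fibration theorem in its relative form \cite{Ka}, the topology of this decomposition relative to $E$ does not change as the balls and tubes shrink to $\tau$. So they have the topology of regular neighborhoods. In dimension two, $D$ and the tubes are discs, and the side of a tube is an arc missing $E$. In dimension three they are balls, and the side of a tube is an annulus missing $E$. Each of these balls meets $E$ in at most one unknotted arc; for $D$ this is Theorem \ref{unknot}.

Let $Q$ be the piece of $M$ over a tube. By \eqref{orb} and \eqref{three} the part of $\partial Q$ over the side is $T^2\times I$. By Lemmas \ref{vertex} and \ref{glue}, $\partial Q$ is then a lens space with a torus action preserving both ends. The image of $\pi_1(\partial Q)$ in $\pi_1(Q)$ is normal. Indeed, in dimension two a Heegaard torus carries $\pi_1(\partial Q)$, so the image is $\Lambda\cap\pi_1(Q)$. In dimension three it is everything by \eqref{orb}. So $Q$ is a ball bundle by Corollary \ref{fill}, and the torus action extends over it.

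By Lemma \ref{glue} the chain formed by the $W_p$ and the $Q$ is toric. Its boundary $\partial W(D)$ is a lens space. The argument just given shows that $W(D)$ is a ball bundle, and so $M$ is toric.
\end{proof}

\section{Concave functions and twisted pieces}

When $X_0$ is an interval a piece can occur which is not toric, a disc bundle over $\RP^2$. We describe it as follows. A \emph{twisted piece} is a union $B\cup_VU$ of a linear ball $B$ with isolated fixed point and a ball bundle $U$ without fixed points. Here $V$ is an invariant solid torus whose complement in $\partial B$ is a solid torus and whose complement in $\partial U$ is $K$.

\begin{lem}[Segment]\label{segment}
Let $\dim X\ge2$. Let $h$ be a concave function on $X$ such that $\{h\ge0\}$ is compact and $h=d_A$ there, where $A=\{h\le0\}$. Suppose that $\{h>0\}$ contains an isolated fixed point $p$ and no limit point of a fixed sphere. Then $h$ is maximal exactly on a shortest path $Z=[p,z]$, possibly a point. For small $\eps$ the piece $W=W(\{h\ge\eps\})$ is twisted, or is toric with lens space boundary and $\chi(W)\le2$. It is a linear ball unless $z\ne p$ is critical for $d_p$.
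\end{lem}

\begin{proof}
Let $\eta$ be an initial vector of a point of $A$ nearest to $p$. If $v$ is an initial vector of $x$, concavity gives $h(x)\le h(p)-d(p,x)\cos d(v,\eta)$. So $p$ is a maximum, and all other maxima have the same initial vector $\zeta$. They form a shortest path $Z=[p,z]$. By \eqref{excess},
\begin{equation}\label{decay}
h(x)\le h(p)-d(p,x)\sin\tilde\angle xpy\qquad\text{for all }y\in Z-p.
\end{equation}
Outside $Z$, moving towards $A$ increases the distance to every point of $Z$, again by concavity. Thus $z$ is the only possible critical point of $d_p$ in $\{h>0\}$, which proves the last claim.

Assume now that $z\neq p$ is critical. Taking $d(p,y)=d(p,x)$ in \eqref{decay} gives $h\le h(p)-c\,d_Z$ near the interior of $Z$. Hence $|\nabla d_Z|\ge c$ there, and the tube of $Z$ is a domain. The function $d_p$ makes the piece over it a product $V\times I$. The flow towards $A$ then shows that $W\cong W_p\cup_VW_z$.

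Lemma \ref{vertex} applies at $p$. In dimension two $Z$ starts at an end of $\Sigma_p$ and so lies in $\partial X$. In dimension three, if $E$ has two branches at $p$, then $\zeta$ is a pole and $Z$ is one of them. If $z\in P$ the same holds at $z$, and $W$ is toric with $\chi(W)=2$.

Let $z\notin P$, and let $w\in\Sigma_z$ point to $p$. Every direction $v$ at $z$ is within $\pi/2$ of $w$, and \eqref{decay} with $y=z$ gives $dh(v)\le-\sin\angle(v,w)$. So $w$ is the only direction at distance at least $\pi/2$ from all directions to $A$. Its lifts therefore form a finite $\pi$-convex subset of $\hat\Sigma_z$, and there are at most two. Consequently the image of $\pi_1(V)=\Z$ has index at most two in $\pi_1(W_z)$, and $W_z$ is a ball bundle by Corollary \ref{fill}.

The complement $V'$ of $V$ in $\partial W_z$ has virtually solvable fundamental group. In dimension two it is a cap. In dimension three its base orbifold is finitely covered by $\hat\Sigma_z$ minus one or two discs. If $V'$ is a solid torus, $W$ is toric by Lemma \ref{glue}. Otherwise $V'=K$ and $W$ is twisted.
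\end{proof}

\begin{lem}[Twisted Pieces]\label{twisted}
The boundary of a twisted piece $W$ has finite fundamental group. Suppose that $M=W\cup_\partial W'$, where $W'$ is twisted, or toric with $\chi(W')\le2$. Then $M$ is toric for a subgroup of bounded index.
\end{lem}

\begin{proof}
The group $G$ preserves a flat metric on $K$. The isometry group of this metric contains a circle of index at most $8$, and we may assume that $G$ lies in it. The circle has two exceptional orbits of order two. Every circle action on a torus or a lens space extends to a $\T^2$ action \cite{Or}. So by Lemma \ref{glue} the circle action extends over $V$, and then over $U$ and $B$.

A circle action on $\partial U=\Sph^1\times\Sph^2$ with two exceptional orbits is free elsewhere, in particular on $V$. Thus $\pi_1(W)=\Z_2$, generated by an exceptional orbit in $Y=\partial W$. The center $p$ of $B$ is the only fixed point in $W$, and it has weights $(1,k)$. So $Y$ is Seifert fibered over $\Sph^2(2,2,k)$ with Euler number $\pm1/k$, and is spherical.

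We extend the circle action over $W'$. If $W'$ is toric, $Y$ is a lens space and Lemma \ref{glue} b) applies. If $W'$ is twisted, we get a second circle action on $Y$ containing $G$. The group $\pi_1(Y)$ is not cyclic, for otherwise its two maps onto $\Z_2$ would agree and $\pi_1(M)$ would be $\Z_2$. So $Y$ has no $\T^2$ action. Each circle preserves a round metric \cite{Or}. Diffeomorphic spherical orbifolds are isometric by de Rham's theorem, and every diffeomorphism of an orientable spherical 3-orbifold is isotopic to an isometry \cite{MSe}. Applying this to $Y/G$, we may assume after an equivariant isotopy that the two metrics agree. The circles are then maximal tori of the centralizer of $G$ in the isometry group. They are conjugate in its identity component, so they can be matched.

The resulting circle action on $M$ has at most three fixed points. Indeed, a fixed surface would be the zero section of a disc bundle $W'$, and the action on $Y$ would be free. Suppose that the singular set of the orbit space $\Sph^3$ contains a circle. It passes through at least two fixed points, by Smith theory and because weights are coprime. It misses $p$, which has a weight equal to one. Then $p$ has weights $(1,1)$, contrary to \eqref{sum}, which holds for every circle action with isolated fixed points.

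So the singular set lies on a smooth arc. Balls and tubes along this arc, and their complement, cut $M$ into linear balls and ball bundles as in section 5. Hence $M$ is toric (cf.\ \cite[Theorem 7.1]{Fi1}).
\end{proof}

Let $o$ be a point converging to $x\in X$, and suppose that $d_o$ has critical points in $W_x/G$. Rescaling by the largest critical value gives a noncompact space $(X',o)$, the \emph{blow-up} at $o$. The piece $W_x$ is equivariantly isotopic to the piece over any large ball in $X'$. In particular $X'$ is a limit in our sense if $W_x$ meets $F$. Let $b$ be the supremum of the Busemann functions of rays from $o$. Then $b$ is convex and proper, and $R-b$ is the distance to $\{b\ge R\}$ on $\{b\le R\}$. Flowing towards $\{b\ge R\}$ shows that $W_x\cong W(\{R-b\ge\eps\})$ for large $R$.

If $o=p$ is an isolated fixed point, then $\dim X'\ge2$. Otherwise $X'$ would be a ray from $p$, on which $d_p$ has no critical point. So Lemma \ref{segment} yields

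\begin{cor}\label{end}
If $F\cap W_x$ is finite and nonempty, then $W_x$ is twisted, or is toric with lens space boundary and $\chi(W_x)\le2$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{seq} for $F$ finite and $\dim X_0=1$]
Here $M=W_0\cup_LW_1$, the union of the pieces at the ends of the interval $X_0$. If both contain fixed points, we apply Corollary \ref{end} and Lemma \ref{glue} or \ref{twisted}. If $W_1$ contains none, it fibers over the circle by Lemma \ref{fib}. Then $\pi_1(L)$ is infinite, so $W_0$ is toric. By Lemma \ref{local} and Corollary \ref{fill}, $W_1$ is a ball bundle, and $M$ is toric.
\end{proof}

\section{Fixed spheres}

Suppose finally that $F$ contains a sphere. Then $G=\Z_m$ acts freely on its normal circles. Let $S$ be a union of fixed spheres and $x\notin S$. Let $w$ be the direction of a shortest path from $x$ to $S$, and $v$ the direction of a path $xx'$ which is shortest between the orbits. At every scale, uniformly on bounded sets,
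\begin{equation}\label{concave}
d_S(x')\le d_S(x)-d(x,x')\langle v,w\rangle+o(1).
\end{equation}
To see this, let $y$ be the foot point of $x$. Let $\alpha$ and $\beta$ be the comparison angles at $x$ and $y$ of the triangle $xyx'$ in $M/G$. Modulo $G$ all normal directions at $y$ are within $\pi/m$ of each other. So the normal component of the direction from $y$ to $x'$ is at most $\cos\beta+o(1)$. Hinge comparison with the geodesic in $S$ along its tangential component gives
\[
d_S(x')\le d(y,x')\cos\beta+o(1)=d_S(x)-d(x,x')\cos\alpha+o(1),
\]
and $\cos\alpha\ge\langle v,w\rangle$. In particular $d_S$ is concave on every limit.

\begin{lem}[Two Sheets]\label{sheets}
Let $W=M$, or let $W=W(D)$ for a domain in a limit in which the fixed spheres become dense. If $F\cap W$ has two $2$-dimensional components, then it has no other components, and $W$ is the union of their normal disc bundles.
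\end{lem}

\begin{proof}
Enlarge $W$ slightly. Let $F_1$ be one surface component and $F_2$ the union of the others. Put $d_j=d_{F_j}$ and $\sigma=\max(d_1,d_2)$, and let $w_j$ denote directions to $F_j$. Call a point balanced if $d_1=d_2$. Rescale so that $\sigma=1$ at an arbitrary balanced point $x'$. In the second case the boundary of the enlargement then moves off to infinity.

For fixed $0<\lambda<1$ let $x$ minimize $\sigma+\lambda d_{Gx'}$. Then $x$ is balanced. If $x\notin Gx'$, first variation gives $tw_1+(1-t)w_2+\lambda v=0$ for some $t\in[0,1]$. The same combination of the inequalities \eqref{concave} gives
\[
1\le\sigma(x)+\lambda\,d(x,Gx')+o(1).
\]
As $\lambda$ is arbitrary, $\sigma\ge1$ everywhere in the limit. So the limits of $F_1$ and $F_2$ are at distance $2$, and $w_1,w_2$ are almost opposite at $x'$. By \eqref{concave} we have $d_1+d_2\equiv2$ in the limit.

Hence each point within $3\sigma(x')$ of a balanced point $x'$ is within $2\sigma(x'')$ of a balanced point $x''$. By connectedness every point of $W$ is of this kind. Now apply \eqref{concave} to the nearer of the $F_j$, with $x'$ the foot point on the other. It shows that $w_1$ and $w_2$ are almost opposite everywhere off $F_1\cup F_2$. So $d_1$ and $d_2$ have no critical points there.

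The gradient of an invariant function $\varphi$ defining a face is tangent to the $F_j$. By semiconcavity $\langle\nabla\varphi,w_j\rangle\ge-o(1)$ for both $j$, whence $\langle\nabla\varphi,w_j\rangle=o(1)$. So there is an invariant gradient-like field tangent to $\partial W$, and its flow gives the decomposition.
\end{proof}

If $F$ contains two spheres, Theorem \ref{seq} now follows from Lemma \ref{glue}. We assume from here on that $S$ is the only fixed sphere, and denote its limit by $S_\infty$. If $\dim X=3$, then $S_\infty\ne X$, since $G$ rotates the fibers.

Let $X$ be a limit with $\emptyset\ne S_\infty\ne X$. If $X=X_0$, put $W=M$ and $h=d_S$. If $X$ is a blow-up, put $W=W(\{R-b\ge\eps\})$ and $h=\min(d_S,R-b)$. By \eqref{concave}, moving towards the orbit of a point where $h>0$ increases $d_S$ at a definite rate on $\{0<d_S\le\eps\}$. It also points inward along $\partial W$. Hence
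\[
W\cong\nu\cup U,\qquad U=W(\{h\ge\eps\}),
\]
where $\nu$ is the normal disc bundle of $S\cap W$.

\begin{lem}\label{complement}
Suppose that $F\cap W=S$ and $W=M$, or that $F\cap W$ is a disc and $\partial W$ is a toric lens space. Then $W$ is toric, and in the second case it is a linear ball.
\end{lem}

\begin{proof}
In both cases $\partial U$ is a union of two invariant solid tori, one of which has a meridian of $S$ as its core. So $\piorb(\partial U/G)$ is generated by an arc of angle $2\pi/m$ on the meridian. Take a regular point near the base point with $h>\eps$, and use the map $\Phi_i$ at its foot point on $S$. It moves our arc, through loops of length $o(1)$ in $(W-F)/G$, to the regular point. So the image of $\piorb(\partial U/G)$ is $\Lambda$.

Being normal, it is all of $\piorb(U/G)$, because $M$ is simply connected. In particular $\{h\ge\eps\}$ is simply connected. By Corollary \ref{fill}, $U$ is a ball bundle, so $W$ is toric. In the second case $W$ is obtained from a toric $\Sph^1\times\Disc^3$ by attaching a 2-handle along a singular orbit, which gives a linear ball.
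\end{proof}

It remains to deal with limits in which $S$ becomes dense. Call $W_x$ a \emph{disc piece} if $F\cap W_x$ is a disc and $\partial W_x$ is a toric lens space.

\begin{lem}[Disc]\label{disc}
In a limit $X$ of dimension at most two, every disc piece is a linear ball. If $\dim X_0=2$ and $S_\infty=X_0$, then $M$ is toric and $\chi(M)=2$.
\end{lem}

\begin{proof}
{\bf Step 1.} A disc piece $W_x$ is a linear ball or has a blow-up $X'$ with $\dim X'>\dim X$.

\smallskip
This is Yamaguchi's rescaling argument \cite{Y3}. Choose finitely many clusters on a small sphere about $x$, so that every direction at $x$ is close to one of them. Each cluster consists of three points in distinct nearby directions, or of one point if $\dim X=1$. The minimum over the clusters of the sum of the distances has a strict local maximum at $x$. Let $o\to x$ be a local maximum of the lifted function on $M/G$.

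If $d_o$ has no critical point, $W_x$ is a connected tubular neighborhood of an orbit, hence a linear ball. Otherwise let $z$ be a farthest critical point, and blow up. Shortest paths from $o$ to the points of a cluster converge to distinct rays. Since $z$ is critical they make angles at least $\pi/2$ with $oz$. Since $o$ is a maximum, all these angles equal $\pi/2$ for some cluster and some choice of paths. This forces $\dim X'>\dim X$.

If $S_\infty\ne X'$, Lemma \ref{complement} applies. This settles disc pieces in limits of dimension two. Renaming the limit, we are left with $\dim X=2$ and $S_\infty=X$. Here either $X=X_0$ and $W=M$, or $X$ is the blow-up of a disc piece $W=W(B(o,R))$.

\smallskip\noindent
{\bf Step 2.} $X$ is a disc or a half plane, respectively.

\smallskip
By Lemma \ref{ball} there are no isolated fixed points in $W$. By \eqref{euler} the fiber is a sphere with two fixed points, so all the groups $\Gamma_x$ are finite. For a disc $D\subset X$ it follows that $b_1(W(D)/G)=0$, and hence $\chi(F\cap W(D))>0$. So if $F\cap\partial W(D)$ consists of two circles, then $F\cap W(D)$ consists of two discs, and $W(D)$ is toric by Lemmas \ref{sheets} and \ref{glue}.

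If $X$ were a sphere, a small disc about a regular point and its complement would thus give two fixed spheres. In the noncompact case $\pi_1(\partial W)$ is finite, because on a toric $\Sph^1\times\Sph^2$ the group $G$ fixes both singular orbits or neither. By Mayer--Vietoris $H_1(W)$ is finite too. So $X$ is simply connected and $\partial B(o,R)$ is an arc.

\smallskip\noindent
{\bf Step 3.} Over $\partial X$ lies a chain of linear balls.

\smallskip
Subdivide the part of $\partial X$ under $W$ so that on each arc the distance from one of its ends belongs to a strainer. Over a neighborhood of this part we get a chain of pieces $W_x$ joined by products $V\times I$ of caps. A cap has boundary $\Sph^2$ and fundamental group of order at most two. So it is a ball or a punctured $\RP^3$ with a linear action, and it meets $F$ in an arc. Hence each $W_x$ meets $F$ in a disc and is a rational homology ball by \eqref{euler}. The order of $H_1(\partial W_x)$ is then a square, so $\partial W_x\neq\RP^3$. Thus all the caps are of the same type.

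They are not punctured projective spaces. In the noncompact case $\partial W$ would be $\RP^3\#\RP^3$. In the compact case $F=S$, so $M$ is a homology sphere and the meridian generates $H_1(M-S)=\Z$. But it would be divisible by two in $V-F$. So each $W_x$ is a disc piece with boundary $\Sph^3$, and is a linear ball by Step 1.

In the noncompact case $\partial W=\Sph^3$. We close up $W$ with a linear ball, which we add to the chain. In both cases we now have a cycle of linear 4-balls, joined along linear 3-balls centered on the fixed set. By the equivariant disc theorem this is a ball bundle, and its fixed set is an annulus. Its complement lies over a disc and is toric by Step 2. By Lemma \ref{glue} the closed manifold is toric. It is simply connected with $\chi=2$, so it is a linear $\Sph^4$ by \cite{OR}. Removing the added ball leaves a linear ball.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{seq}]
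Suppose that $S_\infty\ne X_0$, so that $M=\nu\cup U$. If $U$ contains no fixed point, Lemma \ref{complement} applies. Otherwise $U$ is twisted, or toric with $\chi(U)\le2$. This is Lemma \ref{segment}, or Corollary \ref{end} if $X_0$ is an interval, in which case $S_\infty$ is an end point by concavity. We conclude with Lemma \ref{glue} or \ref{twisted}.

By Lemma \ref{disc} it remains to treat an interval $X_0=S_\infty$. Write $M=W_0\cup_LW_1$. For interior $y$ the piece $W_y\simeq L$ is a metric ball about a fixed point, and it retracts into much smaller concentric balls. So $\pi_1(L)$ is virtually nilpotent by the generalized Margulis lemma \cite{FY1}. Hence $G$ preserves a structure on $L$ modeled on $\Sph^3$, $\Sph^2\times\R$, $\R^3$ or Nil. Since $G$ contains a rotation of large order, the last two are impossible. In the first two, the lifts of this rotation which have fixed points commute, by discreteness. So their axes are one great circle, two polar great circles, or two antipodal lines. It follows that the exterior $L_0$ of $S\cap L$ in $L$ has virtually solvable fundamental group, and is on the list \eqref{three}.

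Suppose that $W_j$ contains an isolated fixed point $p$. As $W_j$ also meets $S$, we can blow up at $p$, and $p\notin S_\infty$ by Lemma \ref{ball}. The concave function $d_S\ge0$ is maximal at $p$, because $\diam\Sigma_p\le\pi/2$. So it is constant on rays from $p$. The maximum set of $h=\min(d_S,R-b)$ is therefore an initial segment of a ray, and its end is not critical for $d_p$. By Lemma \ref{segment} we get $W_j=\nu\cup U$ with $U$ a linear ball. Thus
\[
\Sph^3=L_0\cup\big((S\cap W_j)\times\Sph^1\big),
\]
where $S\cap W_j$ is connected by Lemma \ref{sheets}. This forces $L_0$ to be a solid torus and $S\cap W_j$ to be a disc. By Lemma \ref{glue}, $W_j$ is toric, and $\chi(W_j)=2$.

We now go through the list. If $L_0$ is a solid torus, then $L$ is a toric lens space. Each $W_j$ is of the kind just described or is a disc piece, so $M$ is toric with $\chi(M)\le4$.

In the other two cases $F=S$, and $M$ is a homology sphere. Then $L_0\ne K$, since every homomorphism $\pi_1(K)\to\Z$ is even on $\partial K$, whereas the meridian links $S$ once. So $L_0=T^2\times I$, and $L$ is again a toric lens space. One of the $W_j$ meets $S$ in two discs, and is toric by Lemma \ref{sheets}. The other meets $S$ in an annulus, and is a ball bundle by Lemma \ref{local} and Corollary \ref{fill}. By Lemma \ref{glue}, $M$ is toric.
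\end{proof}

\begin{rem}
(a) The argument gives no value for $N$. Since it passes to limits, it also does not distinguish positive from nonnegative curvature.

(b) We have not shown that the whole group $G$ in Theorem \ref{general} acts in a standard way. For a cyclic group which is trivial on homology, a subgroup is taken in two places: to make $H_p$ connected, and in Lemma \ref{twisted}. We do not know whether this can be avoided when the order has small prime factors.
\end{rem}

\end{document}
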